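\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\trace}{trace}

\begin{document}

\title[Random multilinear inequalities at every polynomial density]
{Random Multilinear Operator Inequalities at Every Polynomial Density}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A multilinear average along arithmetic progressions,
\begin{equation}\label{eq:intro}
\int \E_x\, f_0(x)f_1(x+t)\cdots f_{k-1}(x+(k-1)t)\,d\nu(t),
\end{equation}
is expected to be small unless each of the functions has some polynomial structure.
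What is known depends on the measure $\nu$:
\begin{enumerate}
\item If $\nu$ is Haar measure, then \eqref{eq:intro} is controlled by the Gowers $U^{k-1}$ norm
of any one function \cite{gowers}.
\item If $k=2$, then $\nu$ may be very singular. Decay of $\widehat\nu$ gives control by the $U^2$ norm.
\item If $k=3$, then decay of $\widehat\nu$ does not give control by $U^2$, as Christ \cite{christ}
showed with a paraboloid. The functions in that example are quadratic phases, which the $U^3$ norm does detect.
\end{enumerate}
We prove that for every $k$, power decay of $\widehat\nu$, with any positive exponent, implies that
\eqref{eq:intro} is controlled by a power of some Gowers norm.

Our main application is to the random operators of \cite{christ}. There $\nu$ is carried by a
random subset of $[-N,N]$ of density $N^{-\gamma}$. One asks whether \eqref{eq:intro} lies within
$O(N^{-\varepsilon})$ of its expected value for all functions simultaneously. Christ proved this for
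$\gamma<2^{2-k}$, and left open whether that range could be enlarged. We obtain the optimal range
$\gamma<1$, for every $k$.

Such an inequality implies Szemer\'edi's theorem with differences in the random set, and later work
has concentrated on this consequence. Frantzikinakis, Lesigne and Wierdl obtained it for
$\gamma<2^{2-k}$ independently \cite{flw1}, and then for $\gamma<1/k$ \cite{flw2}. Methods from coding theory
give $\gamma<1/\lceil k/2\rceil$ \cite{bdg},\cite{bg} and $\gamma<2/k$ \cite{bcs}.
Recently Dahia \cite{dahia} reached $\gamma<c/\log\log k$.

An example in \S\ref{section:example} shows that the proof must exploit the collinearity of the points
in \eqref{eq:intro}. The theorems are stated in \S\ref{section:results}. After an entropy bound in
\S\ref{section:entropy}, the deterministic inequality is proved in
\S\S\ref{section:reduction}--\ref{section:proofvn}, and the random results in
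\S\S\ref{section:proofmain}--\ref{section:consequences}.

\section{An Algebraic Obstruction}\label{section:example}

The following is a finite version of Ledrappier's example \cite{ledrappier}; it is not used in the proofs.
Let $\mathbb F$ be the field of order $q=2^\ell$, with $\ell$ prime, and let $G=(\mathbb F^\times)^2$,
written multiplicatively. Every prime factor of $|G|$ exceeds $\ell$. Let $\nu$ be the uniform
probability measure on $\{t\in G: t_1+t_2=1\}$. Its nontrivial Fourier coefficients are normalized Jacobi sums, of modulus at
most $q^{1/2}/(q-2)$. Hence $\sum_\xi|\widehat\nu(\xi)|^4\le 17$.

Put $\phi(t)=(t_2,t_1t_2)$. Both $\phi$ and $t\mapsto\phi(t)t^{-1}$ are automorphisms of $G$.
Let $\psi$ be a nontrivial additive character of $\mathbb F$, and $f(x)=\psi(x_1)$. Then
\[
f(x)f(xt)f(x\phi(t))=\psi\big(x_1(1+t_1+t_2)\big)=1
\]
for every $t$ in the support of $\nu$. Yet for each $s$,
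\[
\norm{f}_{U^s}^{2^s}=\E_{x,h_1,\dots,h_s\in\mathbb F^\times}\,\psi\Big(x\prod_i(1+h_i)\Big)\le\frac{s+1}{q-1}.
\]
Thus control by Gowers norms fails if the multiples $jt$ in \eqref{eq:intro} are replaced by images
of $t$ under automorphisms in general position.

\section{Results}\label{section:results}

Let $\{\chi_n(\omega)\}$ be independent $\{0,1\}$-valued random variables with mean $p$. Put
$\rho_\omega(n)=(Np)^{-1}(\chi_n(\omega)-p)$ for $|n|\le N$, and $\rho_\omega(n)=0$ otherwise.
Let $L_0,\dots,L_M:\Z^2\to\Z$ be linear forms such that no two of $x,y,L_0,\dots,L_M$ are linearly dependent.
The operators of \cite{christ} are
\[
T_\omega(f,g_1,\dots,g_M)(x)=\sum_y f(y)\rho_\omega(L_0(x,y))\prod_{j=1}^M g_j(L_j(x,y)).
\]
Write $\norm{T_\omega}_{\rm op}$ for the norm of $T_\omega$ as a multilinear map
$\ell^2\times(\ell^\infty)^M\to\ell^2$.

\begin{theorem}\label{thm:main}
For every $M\ge1$, every such family of forms, and every $\gamma\in[0,1)$, there are $\varepsilon>0$ and $C<\infty$ with
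\[
\E_\omega\norm{T_\omega}_{\rm op}\le CN^{-\varepsilon}
\qquad\text{whenever $N\ge1$ and $p\ge N^{-\gamma}$.}
\]
\end{theorem}

This fails for $\gamma=1$. Indeed, if $p=1/N$ and $N\ge2$, then $\rho_\omega\equiv-1/N$ on $[-N,N]$ with probability bounded below.

Next let $G$ be a compact metrizable Abelian group, possibly finite. Averages $\E_x$ over $G$ refer to Haar
probability measure. A function is \emph{$1$-bounded} if it is Borel and $|f|\le1$. Write
$\tau^hf(x)=f(x+h)$ and $\Delta_hf=f\cdot\overline{\tau^hf}$. The Gowers norms are given by
\[
\norm{f}_{U^s}^{2^s}=\E_{h\in G^s}\E_x\,\Delta_{h_1}\cdots\Delta_{h_s}f(x).
\]
They increase with $s$, and $\norm{f}_{U^1}=|\E_xf|$. See \cite{taovu} for their standard properties.

\begin{theorem}\label{thm:vn}
For every finite nonempty $A\subset\Z$ and every integer $r\ge1$ there is an integer $s$ with the following property.
Suppose that multiplication by $s!$ is surjective on $G$, and that $\nu$ is a probability measure on $G$ with
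\[
K=\sum_{\xi\in\widehat G}|\widehat\nu(\xi)|^r<\infty .
\]
Then all $1$-bounded functions $f_a$ satisfy
\begin{equation}\label{eq:vn}
\int\Big|\E_x\prod_{a\in A}f_a(x+at)\Big|\,d\nu(t)\le 2K\min_{a\in A}\norm{f_a}_{U^s}^{1/s}.
\end{equation}
\end{theorem}

For instance, on $\Z_P=\Z/P\Z$ with $P$ a large prime, the bound $|\widehat\nu(\xi)|\le P^{-\eta}$ for $\xi\ne0$
gives $K\le2$ with $r=\lceil1/\eta\rceil$. On a torus, the theorem applies to every probability measure with
$\widehat\nu(\xi)=O(|\xi|^{-\eta})$ for some $\eta>0$.

We give two consequences of the power saving in the random inequality. The first is that any density bound in
Szemer\'edi's theorem survives the restriction to random differences. Let $r_k(H)$ be the largest
size of a subset of $\{1,\dots,H\}$ containing no nonconstant $k$-term arithmetic progression.

\begin{theorem}\label{thm:density}
Let $k\ge3$ and $\gamma\in[0,1)$. There is $\varepsilon>0$ such that for $p\ge N^{-\gamma}$ the following holds
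with probability $1-O(N^{-\varepsilon})$. Every $E\subset\{1,\dots,N\}$ with
\[
|E|/N\ge 4r_k(H)/H,\qquad H=\lfloor N^\varepsilon\rfloor,
\]
contains a $k$-term progression whose difference $d\ge1$ satisfies $\chi_d=1$.
\end{theorem}

For $k=3$, the bound $r_3(H)=O(H\exp(-c(\log H)^{1/12}))$ of Kelley and Meka \cite{km} thus shows that
density $\exp(-c'(\log N)^{1/12})$ suffices for large $N$.

The second consequence concerns almost everywhere convergence. Now let $\chi_n$, $n\ge1$, be independent with
mean $n^{-\gamma}$, and let $n_1<n_2<\cdots$ enumerate $\{n:\chi_n=1\}$.

\begin{theorem}\label{thm:pointwise}
Let $\gamma\in[0,1)$. Almost surely, the following holds for every invertible probability preserving system
$(X,\mu,T)$, every $M$, and all $f_1,\dots,f_M\in L^\infty(X)$. With $F_n(x)=\prod_{j=1}^Mf_j(T^{jn}x)$,
\[
\frac1k\sum_{i=1}^kF_{n_i}(x)-\frac{\sum_{n\le n_k}n^{-\gamma}F_n(x)}{\sum_{n\le n_k}n^{-\gamma}}\longrightarrow0
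\qquad\text{for $\mu$-almost every $x$.}
\]
\end{theorem}

By partial summation, the second average converges whenever $N^{-1}\sum_{n\le N}F_n$ does, and has the same limit.
The latter averages converge almost everywhere if $M=2$ \cite{bourgain}, and in $L^2$ for every $M$ \cite{hostkra}.
Both statements therefore hold along $(n_i)$, for all $\gamma<1$.
For almost everywhere convergence with $M=2$, the range obtained in \cite{flw1} was $\gamma<\frac12$.

We do not compute $s$ or $\varepsilon$. Nor do we reach the densities near $N^{-1}\log N$ at which
Szemer\'edi's theorem is conjectured in \cite{flw2} to persist, or treat the maximally modulated operators of \cite{christ}.

\section{An Entropy Bound}\label{section:entropy}

As in \cite{flw2}, randomness will be exploited through a union bound over a net.
Theorem~\ref{thm:vn} allows the net to be taken with respect to a Gowers norm, and such nets are small.

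\begin{proposition}\label{prop:net}
Let $s\ge2$ and $\eta>0$. There is $C\ge1$ such that for all $P\ge2$ and $\theta\in(0,1]$, some family $\mathcal F$ of
$1$-bounded functions on $\Z_P$, with $\log|\mathcal F|\le C\theta^{-C}P^\eta$, has a member
within $U^s$ distance $\theta$ of each $1$-bounded function.
\end{proposition}

The main point, \eqref{eq:inverse} below, is a variant for digits of Castro-Silva's theorem \cite{castro} that Gowers
uniformity is polynomially equivalent to quasirandomness of Cayley hypergraphs.

\begin{proof}
Let $\mathcal D_0$ be the set of $1$-bounded functions, and let $\mathcal D_{j+1}$ consist of all
\begin{equation}\label{eq:dual}
F(x)=\E_{h\in\Z_P^s}\prod_{e\in\{0,1\}^s\setminus\{0\}}f_e(x+e\cdot h),\qquad f_e\in\mathcal D_j.
\end{equation}
We claim that if $f$ is $1$-bounded and $\norm{f}_{U^s}\ge\theta$, then $|\E fF|\ge\theta^{C_j}$ for some $F\in\mathcal D_j$,
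where $C_j$ depends only on $j,s$.
By the definition of the norm, $|\E fF|\ge\theta^{2^s}$ for some $F$ of the form \eqref{eq:dual} with $1$-bounded $f_e$.
This settles $j=0$. To pass from $j$ to $j+1$, replace these $f_e$ one at a time. If currently $|\E fF|\ge\beta$,
write $\E fF=\E f_e\Phi$, where $\Phi$ is $1$-bounded and is determined by the other functions.
Substituting $\overline\Phi$ for $f_e$ and using the Gowers--Cauchy--Schwarz inequality gives
$\beta^2\le\norm{\Phi}_2^2\le\norm{\Phi}_{U^s}$. By induction, $f_e$ can be replaced by a member of $\mathcal D_j$
with $|\E fF|\ge\beta^{2C_j}$. The claim follows.

Fix $m\ge\max(s,s/\eta)$. Let $\mathcal K$ be the convex hull of the functions on $\Z_P^m$ which are products of
$1$-bounded functions of at most $s-1$ coordinates each. It is closed under multiplication.
If $F\in\mathcal D_j$, $y\in\Z_P$ and $|I|\le s-1+j$, then $F(y+\sum_{i\in I}x_i)$ belongs to $\mathcal K$.
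This is trivial if $|I|<s$. Otherwise choose distinct $i_1,\dots,i_s\in I$ and replace $h_l$ by $h_l-x_{i_l}$ in
\eqref{eq:dual}. Every factor loses at least one variable, so induction on $j$ applies.

Let $b=\lceil P^{1/m}\rceil$, and expand each $x\in\{0,\dots,P-1\}$ with $m$ digits in base $b$.
Let $\mathcal T$ be the set of products of $\pm1$-valued functions of $s-1$ digits each. Then $\log|\mathcal T|\le CP^\eta$.
Apply the last two paragraphs with $j=m$, taking the $x_i$ to be the terms of the expansion of $x$.
Splitting factors into real and imaginary parts and passing to extreme points, we find that for $1$-bounded $f$,
\begin{equation}\label{eq:inverse}
\max_{F\in\mathcal T}|\E fF|\ge C^{-1}\norm{f}_{U^s}^C .
\end{equation}

Let $\beta\in(0,1]$. Given a $1$-bounded $f$, start with $g=0$. As long as some $F\in\{\pm1,\pm i\}\mathcal T$ satisfies
$\operatorname{Re}\langle f-g,F\rangle\ge\beta$, replace $g$ by $g+\beta F$. Each step lowers $\norm{f-g}_2^2$ by at least
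$\beta^2$, so there are at most $(4|\mathcal T|+1)^{\beta^{-2}}$ possible outcomes $g$. If $f,f'$ have the same outcome, then
$|\E(f-f')F|\le4\beta$ for all $F\in\mathcal T$. By \eqref{eq:inverse}, $\norm{f-f'}_{U^s}\le\theta$ if $\beta$ is a
small constant times $\theta^C$. Let $\mathcal F$ contain one $f$ for each outcome.
\end{proof}

\section{Reduction of the number of variables}\label{section:reduction}

Here is the idea behind the proof of Theorem~\ref{thm:vn}. Think of a large value of the form in \eqref{eq:vn} as a linear
relation $\sum_{a\in A}c_a\tau^{at}=0$, so that $\tau^t$ is algebraic of bounded degree. Products of algebraic elements are
algebraic. Hence there should be a relation among the powers of $\tau^{t_1+\dots+t_r}$, which is impossible for Gowers uniform functions
because $t_1+\dots+t_r$ has bounded density. The work lies in making Gaussian elimination valid for relations which are
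only weak correlations. This is done by repeated use of Cauchy--Schwarz. Manners \cite{manners} likewise turned algebraic
deductions into Cauchy--Schwarz arguments in the true complexity problem. The passage to sums of
directions is akin to the concatenation theorems of Tao and Ziegler \cite{taoziegler}.

Until the end of \S\ref{section:proofvn}, suppose that Theorem~\ref{thm:vn} fails for some pair $(A_0,r)$.
For each $n$ choose a counterexample $G_n,\nu_n,(f_{a,n})$ with $s=n$. Let $\Lambda_n$ be the left side of \eqref{eq:vn}, and put
$\delta_n=\Lambda_n/(2K_n)$. Then
\begin{equation}\label{eq:counter}
0<\delta_n\le\tfrac12,\qquad K_n\le\delta_n^{-1},\qquad\Lambda_n\ge\delta_n,\qquad\min_a\norm{f_{a,n}}_{U^n}\le\delta_n^n.
\end{equation}
Fix a nonprincipal ultrafilter on the positive integers. We suppress the index $n$, and assertions are understood to hold for
a set of $n$ in the ultrafilter. A number depending on $n$ is \emph{negligible} if for each fixed $C$ its modulus is at most
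$\delta^C$. Otherwise it is \emph{large}. Negligibility is preserved by finite sums, by fixed positive powers, and by multiplication by $K$.
A $1$-bounded function is \emph{uniform} if its $U^l$ norm is negligible for each fixed $l$.

Multiplication by a fixed integer $b\ne0$ is surjective on $G$, hence injective on $\widehat G$.
So $\sum_\xi|\widehat\nu(b\xi)|^r\le K$. By Fourier inversion, if $z_1,\dots,z_r$ are independent with law $\nu$, then
\begin{equation}\label{eq:density}
\pm bz_1\pm\dots\pm bz_r\ \text{ has density at most $K$, for any choice of signs.}
\end{equation}

\begin{lemma}\label{lemma:select}
Let $Y_0,Y_1,\dots$ be $[0,1]$-valued functions on a probability space. If $\E Y_0$ is large and $\E Y_l$ is negligible for each $l\ge1$,
then at some point of the space $Y_0$ is large and each $Y_l$, $l\ge1$, is negligible.
\end{lemma}

\begin{proof}
If $\E Y_0\ge\delta^C$, then $Y_0\ge\delta^{C+1}$ with probability at least $\delta^{C+1}$. By Markov's inequality, this event contains a
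point at which $Y_l\le2^{l+1}\delta^{-C-1}\E Y_l$ for all $l\ge1$.
\end{proof}

A \emph{pattern} is a finite set $W\subset\Z^j$, independent of $n$. For $1$-bounded functions $(f_v)_{v\in W}$ put
\[
\Lambda_W(f)=\E_z\E_x\prod_{v\in W}f_v(x+v\cdot z).
\]
Here and below, the vectors $z,t,t',\sigma$ have independent coordinates with law $\nu$.

\begin{definition}
A point $w$ is \emph{tied} in $W$ if $\Lambda_W(f)$ is large for some family in which $f_w$ is uniform.
A pattern is \emph{free} if it has no tied point. It is \emph{tight} if all its proper subsets are free.
\end{definition}

These notions are unaffected by translation, by permutation of coordinates, and by insertion of a coordinate on which $W$ is constant.
A tied point remains tied if $W$ is enlarged, so subsets of free patterns are free.

\begin{lemma}\label{lemma:equiv}
If $f_w$ is uniform and $\E_z\norm{\prod_{v\in W}\tau^{v\cdot z}f_v}_{U^l}$ is large for some $l\ge1$, then $w$ is tied in $W$.
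\end{lemma}

\begin{proof}
For $h\in G^l$ write $\Delta_h=\Delta_{h_1}\cdots\Delta_{h_l}$. By Jensen's inequality, $\E_h\Lambda_W((\Delta_hf_v)_v)$ is large.
For each $i$, $\E_h\norm{\Delta_hf_w}_{U^i}^{2^i}=\norm{f_w}_{U^{i+l}}^{2^{i+l}}$ is negligible. Choose $h$ by Lemma~\ref{lemma:select}.
\end{proof}

The case $l=1$, together with \eqref{eq:counter}, shows that $A_0$ is not free.

\begin{lemma}\label{lemma:free}
Singletons, two-point subsets of $\Z$, and the diagonals $\{(i,\dots,i):0\le i\le L\}\subset\Z^r$ are free.
\end{lemma}

\begin{proof}
The first case is the definition of the $U^1$ norm. For the second, H\"older's inequality and Parseval's identity give
\[
|\E_z\E_xf(x)g(x+bz)|\le\sum_\xi|\widehat f(-\xi)\widehat g(\xi)\widehat\nu(b\xi)|
\le(K\sup|\widehat f|)^{1/r}\le(K\norm{f}_{U^2})^{1/r}.
\]
For the third, let $u,h$ be Haar distributed. By \eqref{eq:density} and the classical generalized von Neumann inequality,
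which requires only that $L!G=G$,
\[
|\Lambda_W(f)|^2\le K\,\E_h\E_{x,u}\prod_{i=0}^L\Delta_hf_i(x+iu)
\le K\,\E_h\norm{\Delta_hf_j}_{U^L}\le K\norm{f_j}_{U^{L+1}}^2
\]
for each $j$.
\end{proof}

Now split the coordinates into two blocks, writing points of $W$ as $(v,a)$ and the variables as $(z,t)$.
The \emph{row} of $v$ is $W[v]=\{a:(v,a)\in W\}$, and the \emph{column} over $a$ is $W_a=\{v:(v,a)\in W\}$.
For a vector $c$ and a finite set $E$ in the second block, put
\[
W^c=\{(v,a,c),\,(v,c,a):(v,a)\in W,\ a\ne c\},\qquad \pi_EW=\bigcup_{a\notin E}W_a .
\]
When there are more than two blocks, rows and $\pi_E$ refer to the last one, unless another is specified.
Replace $x$ by $x-c\cdot t$ in $\Lambda_W$. The factors from the column over $c$ no longer depend on $t$, and
Cauchy--Schwarz in $(z,x)$ removes them. Therefore
\begin{equation}\label{eq:double}
(w,q)\text{ tied in }W,\ q\ne c\quad\Longrightarrow\quad(w,q,c)\text{ and }(w,c,q)\text{ tied in }W^c.
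\end{equation}

\begin{lemma}\label{lemma:contract}
Suppose that $(w,q)$ is tied in $W$, that $q\notin E$, and that $E\cup W[w]$ is free. Then $w$ is tied in $\pi_EW$.
\end{lemma}

\begin{proof}
We use induction on $|E|$, for all patterns simultaneously. If $E=\emptyset$, take functions showing that $(w,q)$ is tied, and
put $F_{v,t}=\prod_{a\in W[v]}\tau^{a\cdot t}f_{v,a}$. Then $\E_t|\Lambda_{\pi_\emptyset W}((F_{v,t})_v)|$ is large.
Since $W[w]$ is free, Lemma~\ref{lemma:equiv} shows that $\E_t\norm{F_{w,t}}_{U^l}$ is negligible for every $l$.
Choose $t$ by Lemma~\ref{lemma:select}.

Otherwise pick $c\in E$, and put $E'=E\setminus\{c\}$ and
\[
W'=\{(v,a)\in W:a\ne c\}\cup(\pi_EW\times\{c\}).
\]
Directly from the definitions,
\begin{equation}\label{eq:identities}
\pi_{E'}W^c=W',\qquad\pi_{E'}W'=\pi_EW,\qquad E'\cup W'[w]\subset E\cup W[w].
\end{equation}
The point $(w,q,c)$ is tied in $W^c$, the row of $(w,q)$ is $\{c\}$, and $E'\cup\{c\}$ is free.
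By induction, $(w,q)$ is tied in $W'$. A second use of the inductive hypothesis, for $W'$ and $E'$, finishes the proof.
\end{proof}

If the columns are indexed by a tight pattern, they may be merged or copied.

\begin{lemma}\label{lemma:tight}
Let $V$ be tight, let $W=\bigcup_{v\in V}W_v\times\{v\}$, and let $(w,v_0)$ be tied in $W$. Let $v_1\in V$.
\begin{enumerate}
\item[(a)] If $w\notin W_{v_1}$, then $w$ is tied in $W_{v_0}\cup W_{v_1}$.
\item[(b)] Let $v_2\in V\setminus\{v_0,v_1\}$, and form $W'$ by replacing the column over $v_2$ with $W_{v_1}$.
Then $(w,v_0)$ is tied in $W'$. If $v_1=v_0$, then so is $(w,v_2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), use Lemma~\ref{lemma:contract} with $E=V\setminus\{v_0,v_1\}$; the set $E\cup W[w]$ omits $v_1$.
For (b), take $E=V\setminus\{v_1,v_2\}$, so that $\pi_EW^{v_2}=W'$. Apply Lemma~\ref{lemma:contract} to the tied point
$(w,v_0,v_2)$ of $W^{v_2}$; the union of its row with $E$ omits $v_1$. If $v_1=v_0$, apply it also to
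$(w,v_2,v_0)$; now the union omits $v_2$.
\end{proof}

\section{Certificates}\label{section:certificates}

Two tied patterns may owe that property to unrelated functions, and then they cannot be combined.
We therefore place all the relations to be used in a single pattern, which accompanies the tied point throughout the argument.

Let $A\subset A_0$ be minimal among subsets which are not free. Then $A$ is tight, and $|A|\ge3$ by Lemma~\ref{lemma:free}. Put
\[
D=\max A-\min A,\qquad L=D^r,\qquad\Gamma=\{0,\dots,L\}^r,\qquad Q=\{-L,\dots,L\}^r.
\]
Choose distinct $a_0,a_1,a_*\in A$, with $a_0$ tied in $A$. Extend $a_0,a_1$ to a sequence $(a_i)$ of period $2$.
With $e_i$ denoting standard basis vectors, let $y_0=0$ and $y_i=y_{i-1}+(a_i-a_{i-1})e_i$.
The \emph{path} $V_m\subset\Z^m$ consists of the two \emph{ends} $0,y_m$ and the \emph{side points}
\[
y_{i-1}+(a-a_{i-1})e_i,\qquad1\le i\le m,\quad a\in A\setminus\{a_0,a_1\}.
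\]
We call $i$ the \emph{level} of such a point. If $m$ is even, subtracting $y_m$ and reversing the order of the coordinates maps $V_m$ to itself.
This \emph{reversal} exchanges the ends, and sends level $i$ to level $m+1-i$.

\begin{lemma}\label{lemma:path}
If $m\ge2$ is a power of $2$, then $V_m$ is tight and both its ends are tied.
\end{lemma}

\begin{proof}
The path $V_1=A-a_0$ is tight, and $0$ is tied in it. Let $V=V_m$ and $c=y_m$, and form $V^c=\{(a,c),(c,a):a\in V\setminus\{c\}\}$.
Subtracting $(0,c)$ and reversing the last $m$ coordinates turns $V^c$ into $V_{2m}$, and $(0,c),(c,0)$ into its ends.
By \eqref{eq:double}, it remains to show that $V^c$ is tight if $V$ is.

By symmetry it suffices to consider $W=V^c\setminus\{(c,v)\}$. If $(u,c)$ were tied in $W$, then Lemma~\ref{lemma:contract} with
$E=V\setminus\{c,v\}$ would show that $u$ is tied in $V\setminus\{c\}$. If $(c,u)$ were tied, then the same lemma, applied to the first block
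with $E=\emptyset$, would show that $u$ is tied in $V\setminus\{v\}$. Both are impossible.
\end{proof}

Fix a power of two $m>2r+2^{|Q|}$, and write $V=V_m$, $y=y_m$. A side point is \emph{inner} if its level lies in $(r,m-r]$.
A \emph{labelling} $\mathbf I$ assigns a set $I_v\subset Q$ to each side point $v$, with $I_v=\{0\}$ unless $v$ is inner. It determines the pattern
\[
\Sigma_{\mathbf I}=\{(0,y)\}\cup\bigcup_vI_v\times\{v\}\subset\Z^r\times\Z^m,
\]
whose variables we denote by $(t,\sigma)$. Call $\mathbf I$ \emph{live} if $(0,y)$ is tied in $\Sigma_{\mathbf I}\cup(I\times\{0\})$ for some finite $I\subset\Z^r$.

\begin{lemma}\label{lemma:live}
Some live labelling has among its labels all the sets
\[
A_l=\{(a-a_*)e_l:a\in A\setminus\{a_*\}\},\qquad1\le l\le r.
\]
\end{lemma}

\begin{proof}
Begin with all labels equal to $\{0\}$. By Lemma~\ref{lemma:path}, $(0,y)$ is tied in $W=\Sigma_{\mathbf I}\cup\{(0,0)\}$.
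We insert $A_l$ at level $r+l$, for $l=1,\dots,r$ in turn, preserving this property. Before step $l$, the coordinate belonging to $t_l$ vanishes on $W$.

Let $i=r+l$, $v=y_{i-1}+(a_*-a_{i-1})e_i$, and $c=(0,v)$. Apply \eqref{eq:double} with all coordinates in the second block.
After a translation, $((0,y),0)$ is tied in
\[
\{(u,0),\,(c,u-c):u\in W\setminus\{c\}\}.
\]
Use Lemma~\ref{lemma:contract} with $E=\emptyset$ to delete all the new coordinates except the copy of the coordinate belonging to $\sigma_i$;
the row of the tied point is a singleton. The surviving coordinate of $u-c$ lies in $(A-a_*)\setminus\{0\}$.
Rename its variable $t_l$. The resulting pattern is contained in the one obtained from $W$ by giving $v$ the label $A_l$.
\end{proof}

Among the labellings described in Lemma~\ref{lemma:live}, choose one whose set of labels $\mathcal C$ is as large as possible.
Note that $\{0\}\in\mathcal C$. A \emph{certificate} is any labelling whose set of labels is $\mathcal C$.
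The reversal of a certificate is a certificate.

Let $(w,q)\in W\subset\Z^j\times\Z^r$, with variables $(z,t)$. To \emph{attach} $\mathbf I$ at $(w,q)$, in the block $t$, is to form the pattern
\[
\big((W\setminus\{(w,q)\})\times\{0\}\big)\cup\{(w,q+u,v):(u,v)\in\Sigma_{\mathbf I}\}.
\]
Its \emph{tip} is $(w,q,y)$. Each attachment introduces $m$ new variables $\sigma$, but reuses $t$.

\begin{definition}
The point $(w,q)$ is \emph{certified} in $W$, with respect to $t$, if the tip is tied after some certificate is attached at $(w,q)$ in the block $t$.
A set $S\subset\Gamma$ is \emph{independent} if none of its points is certified in $S$; here $j=0$.
\end{definition}

Subsets of independent sets are independent, since enlarging a pattern preserves tied points.

\begin{lemma}\label{lemma:labels}
Let $q\in S\subset\Gamma$. Then $q$ is certified in $S$ if and only if $(S-q)\setminus\{0\}\in\mathcal C$.
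Every free subset of $\Gamma$ is independent.
\end{lemma}

\begin{proof}
Put $I=(S-q)\setminus\{0\}\subset Q$. Attaching $\mathbf I$ at $q$ gives a translate of $\Sigma_{\mathbf I}\cup(I\times\{0\})$.
If $I\in\mathcal C$, take a live certificate, and use Lemma~\ref{lemma:tight}(b) to copy $I$ into the column over $0$. Thus $q$ is certified.

Conversely, suppose that $\mathbf I$ certifies $q$. There are more than $2^{|Q|}$ inner points, so two have the same label.
Copy $I$ from the column over $0$ to one of these. The result is a live labelling with set of labels $\mathcal C\cup\{I\}$, so $I\in\mathcal C$ by maximality.
Moreover, Lemma~\ref{lemma:tight}(a), with $v_0=y$ and $v_1=0$, shows that $q$ is tied in $S$.
\end{proof}

The next lemma is the central step. When $t$ is doubled to $(t,t')$, Cauchy--Schwarz alone gives each copy of the point a certificate in its own block.
We need a single copy to carry certificates in both blocks.

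\begin{lemma}\label{lemma:both}
Let $(w,q)$ be certified in $W$, let $c\in\Z^r\setminus\{q\}$, and let $I\in\mathcal C$. In the pattern $W^c$, with variables $(z,t,t')$, replace
$(w,c,q)$ by the set $\{w\}\times(c+I)\times\{q\}$. Then:
\begin{enumerate}
\item[(a)] some certificate can be attached at $(w,q,c)$ in the block $t$ so that its tip is certified with respect to $t'$;
\item[(b)] some certificate can be attached at $(w,q,c)$ in the block $t'$ so that its tip is certified with respect to $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Attach to $W$ a certificate $\mathbf I$ whose tip is tied. Let $v_*$ be a side point of level $1$.
The columns over $v_*$ and $y$ are equal, so $(w,q,v_*)$ is also tied, by Lemma~\ref{lemma:tight}(b).
Take functions which show this: $g$ at the tip, $g_{u,v}$ at $(w,q+u,v)$, and $f_{v,a}$ at the remaining points $(v,a,0)$.
Thus $g_{0,v_*}$ is uniform, and the value $\Lambda$ of the form is large. Define contractions on $L^2(G)$ by
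\begin{align*}
\alpha_tF&=\E_\sigma\ \tau^{y\cdot\sigma}F\cdot\prod_v\prod_{u\in I_v}\tau^{u\cdot t+v\cdot\sigma}g_{u,v},\\
Z_{z,t}F&=\tau^{w\cdot z+(q-c)\cdot t}F\cdot\prod_{\substack{(v,a)\in W\setminus\{(w,q)\}\\ a\ne c}}\tau^{v\cdot z+(a-c)\cdot t}f_{v,a}.
\end{align*}
The operator $\alpha_t$ is a product of $m$ operators, one for each level. The $i$-th has the form
\[
F\mapsto\E_{\sigma_i}\,\Phi_i(x,\sigma_i)F(x+(a_i-a_{i-1})\sigma_i),\qquad|\Phi_i|\le1.
\]
Group the first $r$ and the last $r$ factors, which do not involve $t$. This gives $\alpha_t=H_0\beta_tH_1$, where all three operators are contractions.
By \eqref{eq:density}, $H_0$ and $H_1$ have kernels bounded by $K$. In particular, $\alpha_t$ has trace norm at most $K^2$.

Discarding the column over $c$ gives $|\Lambda|\le\E_z\norm{\E_tZ_{z,t}\alpha_tg}_2$. We discard $g$ as well, by passing to the Hilbert--Schmidt norm:
\begin{equation}\label{eq:HS}
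|\Lambda|^2\le\E_z\norm{\E_tZ_{z,t}\alpha_t}_{\HS}^2=\E_{t,t'}\trace(YB),
\end{equation}
where $Y=\E_zZ_{z,t'}^*Z_{z,t}$ and $B=\alpha_t\alpha_{t'}^*$.

Fix $t,t'$, and take a singular value decomposition $B\psi_i=\lambda_i\phi_i$, $B^*\phi_i=\lambda_i\psi_i$.
The inequality $\lambda_{2i-1}(B)\le\lambda_i(\alpha_t)\lambda_i(\alpha_{t'})$ for singular values in decreasing order gives
$\sum_i\lambda_i^{1/2}\le2K^2$. Also $\lambda_i\phi_i=B\psi_i=H_0\zeta_i$ with $\norm{\zeta_i}_2\le1$. Put $R=BYBB^*$. Then
\[
\langle H_0^*RH_0\zeta_i,\zeta_i\rangle=\lambda_i^5\langle Y\phi_i,\psi_i\rangle .
\]
Since $|\langle Y\phi_i,\psi_i\rangle|\le1$, it follows that
\[
|\trace(YB)|\le\sum_i\lambda_i|\langle Y\phi_i,\psi_i\rangle|\le2K^2\norm{H_0^*RH_0}_{\HS}^{1/10}.
\]
The functions $k_x=K^{-1}H_0(\cdot,x)$ are $1$-bounded and do not depend on $t,t'$, and
\[
\norm{H_0^*RH_0}_{\HS}^2=K^4\,\E_{x,x'}|\langle Rk_x,k_{x'}\rangle|^2.
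\]
By \eqref{eq:HS} and Jensen's inequality, we can fix $x,x'$ so that $\E_{t,t'}|\langle Rk_x,k_{x'}\rangle|$ is large. This quantity equals
\begin{equation}\label{eq:chains}
\E_{t,t'}\Big|\E_z\big\langle Z_{z,t}\,\alpha_t\alpha_{t'}^*\alpha_{t'}\alpha_t^*k_x,\ Z_{z,t'}\,\alpha_{t'}\alpha_t^*k_{x'}\big\rangle\Big|.
\end{equation}

We translate \eqref{eq:chains} back into patterns. The adjoint $\alpha_t^*$ has the same form as $\alpha_t$, with the certificate reversed
and the functions conjugated. So \eqref{eq:chains} concerns the following pattern. Start with $W^c$.
At $(w,q,c)$ attach four certificates, each at the tip of the preceding one, in the blocks $t,t',t',t$.
At $(w,c,q)$ attach two in the same way, in the blocks $t',t$. The fourth certificate of the first chain carries the uniform function
$\overline{g_{0,v_*}}$, at a side point labelled $\{0\}$. That point is tied, by Lemma~\ref{lemma:equiv} with $l=1$.
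By Lemma~\ref{lemma:tight}(b), so is the final tip of the first chain.

Any one of the six certificates can now be removed from its chain: apply Lemma~\ref{lemma:tight}(a) to its block $\sigma$, merging the columns over $0$ and $y$.
These columns are disjoint, since the point of attachment was deleted, and points beyond the tip have nonzero coordinates in later blocks.
The final tip of the first chain remains tied.

Remove in this way the first certificate of the second chain. For the remaining certificate of that chain, which is attached in the block $t$,
merge instead the column over $0$ with a column labelled $I$. The latter does not contain the tied point, and the effect is to replace
$(w,c,q)$ by $\{w\}\times(c+I)\times\{q\}$. Finally, remove the last two certificates of the first chain to obtain (a), or the first two to obtain (b).
\end{proof}

For certified points, independence can take the place of freeness in Lemma~\ref{lemma:contract}.

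\begin{lemma}\label{lemma:contract2}
Suppose that $(w,q)$ is certified in $W$, that $q\notin E$, and that $E\cup W[w]$ is an independent subset of $\Gamma$. Then $w$ is tied in $\pi_EW$.
\end{lemma}

\begin{proof}
Again we use induction on $|E|$. Let $E=\emptyset$. Attach a certificate whose tip is tied, and take functions showing this.
Use the notation of the last proof, with the function $g$ at the tip now uniform. Put
\[
F_{w,t}=\tau^{q\cdot t}\alpha_tg\cdot\prod_{a\in W[w]\setminus\{q\}}\tau^{a\cdot t}f_{w,a},
\]
and $F_{v,t}=\prod_{a\in W[v]}\tau^{a\cdot t}f_{v,a}$ for $v\ne w$. Then $\E_t|\Lambda_{\pi_\emptyset W}((F_{v,t})_v)|$ is large.
Suppose that $\E_t\norm{F_{w,t}}_{U^l}$ were large for some $l$. By the triangle inequality, the average over $\sigma$ in $\alpha_t$ could be moved outside the norm.
Lemma~\ref{lemma:equiv} would then show that $q$ is certified in $W[w]$, contrary to independence. So we may choose $t$ by Lemma~\ref{lemma:select}.

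Now let $c\in E$, and define $E',W'$ as in \eqref{eq:identities}. By Lemma~\ref{lemma:both}(a) with $I=\{0\}$, a certificate $\mathbf I$ can be attached to $W^c$ at
$(w,q,c)$, in the block $t$, so that its tip is certified with respect to $t'$. All the attached points have $t'$-coordinate $c$, and the row of the tip in that block is $\{c\}$.
Apply the inductive hypothesis to the block $t'$ and the set $E'$. By \eqref{eq:identities}, the resulting pattern is $W'$ with $\mathbf I$ attached at $(w,q)$, and its tip is tied.
Thus $(w,q)$ is certified in $W'$. Apply the inductive hypothesis once more, to $W'$ and $E'$.
\end{proof}

\section{Proof of Theorem~\ref{thm:vn}}\label{section:proofvn}

Call $S\subset\Gamma$ a \emph{circuit} if it is not independent, but all its proper subsets are. Circuits are nonempty.

\begin{lemma}\label{lemma:exchange}
Every point of a circuit is certified in it.
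\end{lemma}

\begin{proof}
Some point $q$ of the circuit $S$ is certified. Let $c\in S\setminus\{q\}$. By Lemma~\ref{lemma:both}(b) with $I=\{0\}$, a certificate $\mathbf I$ can be attached to $S^c$ at $(q,c)$,
in the block $t'$, so that its tip is certified with respect to $t$. Apply Lemma~\ref{lemma:contract2} to the block $t$, with $E=S\setminus\{q,c\}$.
This is permitted, because the row of the tip is $\{q\}$ and $S\setminus\{c\}$ is independent.
The column over $c$ contributes $S\setminus\{c\}$, and the column over $q$ contributes $\mathbf I$, attached at $c$. Hence $c$ is certified in $S$.
\end{proof}

\begin{lemma}\label{lemma:eliminate}
If $S\ne S'$ are circuits and $c\in S\cap S'$, then $(S\cup S')\setminus\{c\}$ is not independent.
\end{lemma}

\begin{proof}
Choose $q\in S\setminus S'$. By Lemmas~\ref{lemma:exchange} and~\ref{lemma:labels}, $q$ is certified in $S$, and $I=(S'-c)\setminus\{0\}$ belongs to $\mathcal C$.
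With this $I$, the pattern in Lemma~\ref{lemma:both} is
\[
\big((S\setminus\{c\})\times\{c\}\big)\cup\big(\{c\}\times(S\setminus\{q,c\})\big)\cup\big((S'\setminus\{c\})\times\{q\}\big).
\]
By part (a) of that lemma, a certificate $\mathbf I$ can be attached at $(q,c)$, in the block $t$, so that its tip is certified with respect to $t'$.
Apply Lemma~\ref{lemma:contract2} to the block $t'$, with $E=S\setminus\{q,c\}$. The row of the tip is $\{c\}$, and $S\setminus\{q\}$ is independent.
Since $q\notin S'$, the result is $(S\cup S')\setminus\{c\}$ with $\mathbf I$ attached at $q$. So $q$ is certified in this set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vn}]
Lemma~\ref{lemma:eliminate} is the circuit elimination axiom. Therefore our independent sets are those of a matroid on $\Gamma$ \cite[Chapter~1]{oxley}.
In particular, no independent set has more elements than a spanning set.

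Let $x\in\Gamma$ have a coordinate $x_l\ge D$. The set $x+(A-\max A)e_l$ lies in $\Gamma$. By Lemma~\ref{lemma:labels} it is a circuit, since $A_l\in\mathcal C$ and
its proper subsets are free. Hence $x$ is spanned by points with smaller coordinate sum. It follows that $\{0,\dots,D-1\}^r$ spans $\Gamma$, so
independent sets have at most $D^r=L$ elements.

But the diagonal of $\Gamma$ has $L+1$ elements, and is independent by Lemmas~\ref{lemma:free} and~\ref{lemma:labels}.
This contradiction proves the theorem.
\end{proof}

This last count is the step which has no counterpart for the configuration in \S\ref{section:example}.

\section{Proof of Theorem~\ref{thm:main}}\label{section:proofmain}

We return to ordinary notation. Let $A\subset\Z$ be any finite set with $0\in A$ and $|A|\ge2$. For finitely supported $\rho:\Z\to\mathbb R$, put
\[
\norm{\rho}_A=\sup\Big|\sum_{x,d\in\Z}\rho(d)\prod_{a\in A}f_a(x+ad)\Big|.
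\]
The supremum is over all families in which some two functions have $\ell^2$ norm at most $1$, and the others are $1$-bounded.

\begin{proposition}\label{prop:random}
Let $\eta\in(0,1]$. There are $\varepsilon>0$ and $C<\infty$, depending on $A,\eta$, with the following property. Let $N^{\eta-1}\le p\le1$, and let $\chi_d$, $|d|\le N$, be independent
$\{0,1\}$-valued random variables with means $p_d\le p$. Then $\rho(d)=(Np)^{-1}(\chi_d-p_d)$, extended by zero, satisfies $\E_\omega\norm{\rho}_A\le CN^{-\varepsilon}$.
\end{proposition}

\begin{proof}
Always $\norm{\rho}_A\le\sum_d|\rho(d)|\le2N+1$, so we may assume that $N$ is large. Let $h=\max_{a\in A}|a|$, and choose a prime $P\in[4hN,8hN]$.
Regard $\tilde\rho=(N/P)\rho$ as a function on $\Z_P$. Since $Pp\ge P^\eta$, Bernstein's inequality gives, for each fixed $1$-bounded $F$,
\begin{equation}\label{eq:bernstein}
\Big|\sum_d\tilde\rho(d)F(d)\Big|\le P^{-\eta/4}
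\end{equation}
except with probability at most $4\exp(-cP^{\eta/2})$, where $c>0$ is absolute.

Let $r=\lceil4/\eta\rceil$, and take $s$ from Theorem~\ref{thm:vn}; we may assume $s\ge2$. Apply Proposition~\ref{prop:net} with exponent $\eta/4$,
and with $\theta$ a sufficiently small negative power of $P$, to obtain $\mathcal F$ with $\log|\mathcal F|\le CP^{\eta/3}$.
Outside an event of probability $O(\exp(-P^{\eta/3}))$, \eqref{eq:bernstein} holds for all characters $F$, and for all functions
$F(d)=\E_x\prod_af_a(x+ad)$ with $f_a\in\mathcal F$. The exceptional event contributes $O(N^{-1})$ to the expectation. Fix $\omega$ outside it.

The measure $\mu=\tilde\rho+2/P$ dominates $|\tilde\rho|$, because $\tilde\rho\ge-1/P$. Its mass lies in $[1,3]$, and $|\widehat\mu(\xi)|\le P^{-\eta/4}$ for $\xi\ne0$.
Theorem~\ref{thm:vn} therefore applies to its normalization, with $K\le2$. Consequently the form
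\[
\Lambda(f)=\sum_d\tilde\rho(d)\,\E_x\prod_{a\in A}f_a(x+ad)
\]
satisfies $|\Lambda(f)|\le12\min_a\norm{f_a}_{U^s}^{1/s}$ for $1$-bounded functions. Replacing the $f_a$ one at a time by members of $\mathcal F$, we obtain
\begin{equation}\label{eq:bounded}
|\Lambda(f)|\le C\theta^{1/s}+P^{-\eta/4}\le CP^{-3\varepsilon}
\end{equation}
for all $1$-bounded functions, with some $\varepsilon\in(0,\eta/12]$.

Suppose next that two of the functions are merely of norm at most $1$ in $L^2(\Z_P)$, with normalized measure. Split each at height $P^\varepsilon$.
By \eqref{eq:bounded}, the two lower parts contribute $O(P^{-\varepsilon})$. Each upper part has $L^1$ norm at most $P^{-\varepsilon}$.
For $a\ne a'$ and $f,f'\ge0$, Parseval's identity gives
\[
\sum_d\mu(d)\,\E_xf(x+ad)f'(x+a'd)\le3\norm{f}_1\norm{f'}_1+P^{-\eta/4}\norm{f}_2\norm{f'}_2 .
\]
Hence the other terms are also $O(P^{-\varepsilon})$.

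To return to $\Z$, split the sum over $x$ into intervals $J$ of length $N$, and absorb the cutoff in $f_0$.
Each piece involves only the values of the functions on $J+[-hN,hN]$, which embeds in $\Z_P$.
It is therefore bounded by $CP^{-\varepsilon}$ times the product of the two $\ell^2$ norms over that interval.
These intervals have bounded overlap, and Cauchy--Schwarz completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Pair $T_\omega(f,g_1,\dots,g_M)$ with a unit vector in $\ell^2$, obtaining a sum over $\Z^2$. Choose a basis of $\Z^2$, with coordinates $(u,d)$, in which $L_0=bd$ for some integer $b\ge1$.
The other $M+2$ forms become $\alpha_ju+\beta_jd$, with $\alpha_j\ne0$. Put $\alpha=\prod_j|\alpha_j|$, $a_j=\alpha\beta_j/\alpha_j$, and $x=\alpha u$.
The $a_j$ are distinct integers, and the $j$-th form equals $\alpha_j(x+a_jd)/\alpha$.
Thus the $j$-th factor is a function of $x+a_jd$, which has the same norms when extended by zero. The condition $\alpha\mid x$ is a $1$-bounded function of $x$.
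Hence $\norm{T_\omega}_{\rm op}\le\norm{\rho_\omega(b\,\cdot)}_A$, where $A$ consists of $0$ and the $a_j$. Apply Proposition~\ref{prop:random} with $\eta=1-\gamma$.
\end{proof}

\section{Consequences}\label{section:consequences}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
Let $A=\{0,\dots,k-1\}$, and let $\rho$ be the restriction of $\rho_\omega$ to $[1,N]$. By Proposition~\ref{prop:random}, $\E_\omega\norm{\rho}_A\le CN^{-5\varepsilon}$ for some $\varepsilon\in(0,1)$.
So $\norm{\rho}_A<H^{-4}$ with probability $1-O(N^{-\varepsilon})$.

We count progressions by the averaging argument of Varnavides \cite{varnavides}. Consider the sets $x+d\{0,\dots,H-1\}$ with $-N<x\le N$ and $1\le d\le N/H$.
On average they contain $H|E|/(2N)\ge2r_k(H)$ points of $E$. Hence a proportion at least $1/H$ of them contain more than $r_k(H)$ points, and so contain a $k$-term progression in $E$.
Each progression arises at most $H^2$ times. Thus $E$ contains at least $N^2/H^4$ progressions with positive difference. If $\chi_d=0$ for all their differences, then
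\[
N/H^4\le\Big|\sum_{x,d}\rho(d)\prod_{a\in A}\mathbf 1_E(x+ad)\Big|\le N\norm{\rho}_A,
\]
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pointwise}]
We may assume that $|f_j|\le1$. Let $A=\{0,\dots,M\}$. If $\rho$ is supported in $[1,N]$, then
\begin{equation}\label{eq:transfer}
\Big\|\sum_n\rho(n)F_n\Big\|_{L^1(X)}\le\sqrt2\,\norm{\rho}_A .
\end{equation}
Indeed, for a suitable unimodular $f_0$, the left side equals $\int\sum_n\rho(n)\prod_{j=0}^Mf_j(T^{u+jn}x)\,d\mu(x)$ for every $u$.
Average over $1\le u\le N$, and apply the definition of $\norm{\rho}_A$ to the functions $u\mapsto f_j(T^ux)$, restricted to $[1,N]$ for $j=0$ and to $[1,2N]$ for $j=1$.

For rational $\lambda\in(1,2]$, let $J_i=[\lambda^i,\lambda^{i+1})$ and
\[
\rho_i(n)=\lambda^{-i(1-\gamma)}(\chi_n-n^{-\gamma})\mathbf 1_{J_i}(n).
\]
Proposition~\ref{prop:random}, with $N=\lceil\lambda^{i+1}\rceil$ and $p=\lambda^{-i\gamma}$, gives $\E_\omega\norm{\rho_i}_A\le C\lambda^{-i\varepsilon}$.
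So almost surely $\sum_i\norm{\rho_i}_A<\infty$ for all $M$ and all such $\lambda$. This event does not depend on the system.
On it, \eqref{eq:transfer} shows that for almost every $x$,
\[
\sum_{n\in J_i}(\chi_n-n^{-\gamma})F_n(x)=o(\lambda^{i(1-\gamma)}).
\]
The case $F_n\equiv1$ gives $\sum_{n\in J_i}(\chi_n+n^{-\gamma})\le(2(\lambda-1)+o(1))\lambda^{i(1-\gamma)}$, which controls an incomplete block.
Sum over the blocks meeting $[1,N]$, and then let $\lambda\to1$. We obtain
\[
\sum_{n\le N}(\chi_n-n^{-\gamma})F_n(x)=o(N^{1-\gamma})
\]
almost everywhere. In particular $\sum_{n\le N}\chi_n\sim\sum_{n\le N}n^{-\gamma}\asymp N^{1-\gamma}$. Taking $N=n_k$ proves the theorem.
\end{proof}

\begin{thebibliography}{25}

\bibitem{bourgain}
J.~Bourgain, {\em Double recurrence and almost sure convergence},
J. Reine Angew. Math. 404 (1990), 140--161.

\bibitem{bcs}
J.~Bri\"et and D.~Castro-Silva, {\em On the threshold for Szemer\'edi's theorem with random differences},
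arXiv:2304.03234.

\bibitem{bdg}
J.~Bri\"et, Z.~Dvir, and S.~Gopi, {\em Outlaw distributions and locally decodable codes},
Theory Comput. 15 (2019).

\bibitem{bg}
J.~Bri\"et and S.~Gopi, {\em Gaussian width bounds with applications to arithmetic progressions in random settings},
arXiv:1711.05624.

\bibitem{castro}
D.~Castro-Silva, {\em Quasirandom additive sets and Cayley hypergraphs}, arXiv:2305.03012.

\bibitem{christ}
M.~Christ, {\em On random multilinear operator inequalities}, arXiv preprint, 2011.

\bibitem{dahia}
G.~Dahia, {\em Szemer\'edi's theorem with random differences and arithmetic Kakeya}, arXiv:2610.18859.

\bibitem{flw1}
N.~Frantzikinakis, E.~Lesigne, and M.~Wierdl,
{\em Random sequences and pointwise convergence of multiple ergodic averages}, arXiv:1012.1130.

\bibitem{flw2}
\bysame, {\em Random differences in Szemer\'edi's theorem and related results}, arXiv:1307.1922.

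\bibitem{gowers}
W.~T.~Gowers, {\em A new proof of Szemer\'edi's theorem}, Geom. Funct. Anal. 11 (2001), 465--588.

\bibitem{hostkra}
B.~Host and B.~Kra, {\em Nonconventional ergodic averages and nilmanifolds},
Ann. of Math. (2) 161 (2005), 397--488.

\bibitem{km}
Z.~Kelley and R.~Meka, {\em Strong bounds for 3-progressions}, arXiv:2302.05537.

\bibitem{ledrappier}
F.~Ledrappier, {\em Un champ markovien peut \^etre d'entropie nulle et m\'elangeant},
C. R. Acad. Sci. Paris S\'er. A-B 287 (1978), A561--A563.

\bibitem{manners}
F.~Manners, {\em True complexity and iterated Cauchy--Schwarz}, arXiv:2109.05731.

\bibitem{oxley}
J.~Oxley, {\em Matroid Theory}, second edition, Oxford University Press, 2011.

\bibitem{taovu}
T.~Tao and V.~Vu, {\em Additive Combinatorics}, Cambridge University Press, 2006.

\bibitem{taoziegler}
T.~Tao and T.~Ziegler, {\em Concatenation theorems for anti-Gowers-uniform functions and Host--Kra characteristic factors},
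arXiv:1603.07815.

\bibitem{varnavides}
P.~Varnavides, {\em On certain sets of positive density}, J. London Math. Soc. 34 (1959), 358--360.

\end{thebibliography}
\end{document}
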